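\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\G}{\mathsf{G}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\PSL}{\mathsf{PSL}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\tp}{\mathsf{T}}
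\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Volumes of Anosov moduli spaces]{Moduli spaces of Anosov surface groups have finite volume exactly in rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the moduli space of unmarked Anosov representations of a closed surface group into a non-compact simple linear Lie group $\G$ has finite Atiyah--Bott--Goldman volume if and only if $\G$ has real rank one. In rank one, where these representations are the convex cocompact ones, the volume in genus $g$ equals $(2g)!$ up to exponential factors. The upper bound holds for every domain of discontinuity of the mapping class group in the smooth character variety.
\end{abstract}
\maketitle

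\section{Introduction}

Fix a closed oriented surface $S$ of genus $g\ge2$ and a connected non-compact linear Lie group $\G$ whose Lie algebra is simple over $\bR$. The smooth part $\cX_\G(S)$ of the character variety of $\pi_1(S)$ has dimension $2N$, where $N=(g-1)\dim\G$. It carries the Atiyah--Bott--Goldman symplectic form $\omega$ \cite{G84}, and hence the measure $\vol=|\omega^N|/N!$, which the mapping class group $\Mod(S)$ preserves.

Let $\cA_\G(S)\subset\cX_\G(S)$ be the open set of representations that are Anosov with respect to a minimal parabolic subgroup. The action of $\Mod(S)$ on it is properly discontinuous \cite{Lab,GW}, and we call
\[
\cM_\G(S):=\cA_\G(S)/\Mod(S)
\]
the \emph{Anosov moduli space}. For $\PSL_2(\bR)$ it consists of two copies of the Riemann moduli space, with a multiple of the Weil--Petersson measure, and its volume is finite. On the other hand, Labourie and McShane \cite{LM} expected infinite volumes for Hitchin representations. Choi and Jung \cite{CJ} proved this for the Hitchin components of all split groups of higher rank and for the maximal components of $\mathsf{Sp}_{2n}(\bR)$, $n\ge2$; see also \cite{AKKLJ}. We determine for every $\G$ which of the two behaviors occurs.

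\begin{thm}[Main Theorem]\label{thm:main}
The volume of $\cM_\G(S)$ is finite if and only if the real rank of $\G$ is one.
\end{thm}

The points of $\cA_\G(S)$ are Anosov for every proper parabolic subgroup, so the theorem also holds for any other choice of parabolic.

In rank one, $\cA_\G(S)$ is the space of convex cocompact representations. Examples are the quasi-Fuchsian groups in $\PSL_2(\bC)$ and their analogues acting on real, complex, quaternionic and octonionic hyperbolic spaces. Each of these families therefore has a canonical probability measure on its moduli space. We also find the order of growth of the total volume.

\begin{thm}\label{thm:growth}
If $\G$ has real rank one, there is $C=C(\G)>1$ such that, for every $g\ge2$,
\[
C^{-g}(2g)!\le\vol\cM_\G(S)\le C^g(2g)!.
\]
\end{thm}

For $\PSL_2(\bR)$ this is the estimate of Schumacher and Trapani \cite{ST}, later refined to an asymptotic expansion by Mirzakhani and Zograf \cite{MZ}. Note that the factorial term does not depend on $\G$, although the dimension of the moduli space does.

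A domain of discontinuity for $\Mod(S)$ can be larger than the convex cocompact locus, as Remfort-Aurat \cite{RA} shows for $\mathsf{PU}(2,1)$. Our upper bound does not use discreteness and covers all such domains.

\begin{thm}\label{thm:domain}
If $\G$ has real rank one, there is $C=C(\G)$ such that
\[
\vol(U/\Mod(S))\le C^g(2g)!
\]
for every $g\ge2$ and every invariant open set $U\subset\cX_\G(S)$ on which $\Mod(S)$ acts properly discontinuously.
\end{thm}

We know of no earlier finiteness theorem for these moduli spaces beyond the Fuchsian case. For quasi-Fuchsian space one could also argue from Kawai's description of $\omega$ \cite{Kaw} and Nehari's inequality, but that relies on simultaneous uniformization. For $\SL_3(\bR)$, finite volumes have been obtained after truncating or weighting the Hitchin moduli space; see Sun \cite{Sun}, Cao \cite{Cao2} and the references there.

To prove Theorem~\ref{thm:domain}, we measure in two ways the set of pairs consisting of a Riemann surface and a representation of small energy on it. For a fixed Riemann surface, these representations have volume at most $C^g$. We check this on one convenient surface, and transfer it to all others using Hitchin's circle action \cite{Hit}, in the spirit of Duistermaat and Heckman \cite{DH}. (For complex groups, volumes defined by this action are studied in \cite{MNS,Cao1}.) For a fixed representation in rank one, the domination theorem of Deroin and Tholozan \cite{DT} provides a Teichm\"uller ball of suitable surfaces. We measure this ball with the Bergman kernel, whose total mass is controlled by McMullen's K\"ahler hyperbolicity theorem \cite{McM}.

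The lower bound comes from deforming all finite covers of one genus two example. Kahn and Markovi\'c \cite{KM} use covers in a similar way to count surface subgroups. In higher rank we use the technique of Choi and Jung \cite{CJ}: a Goldman flow that is not parallel to the Dehn twist carries a set of positive volume to infinitely many different places in the moduli space. In our setting the flow need not preserve the Anosov property, and the main point is to show that it returns to $\cA_\G(S)$ infinitely often.

\subsection*{Outline of the paper}
Section~\ref{sec:prelim} collects what we need about Anosov representations and the symplectic form. Section~\ref{sec:energy} contains the estimates on energy sublevel sets and on the Bergman measure. In Section~\ref{sec:deform} we construct the two families of Anosov representations that give the lower bounds. The three theorems are deduced in Section~\ref{sec:proofs}, and Section~\ref{sec:questions} lists some questions.

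\section{Anosov representations and their moduli spaces}\label{sec:prelim}

Except in Section~\ref{sec:flow}, where the genus is fixed, the constants $C,c>0$ and those implicit in $O(\cdot)$ are independent of $g$. Their values may change from line to line.

\subsection{Lie groups}
We realize $\G$ as the identity component of a real algebraic subgroup of $\SL_m(\bR)$ that is stable under transposition. Let $\K$ be its orthogonal subgroup, $\fg=\mathfrak k\oplus\mathfrak p$ the Cartan decomposition, $B$ the Killing form, and $o$ the base point of $\G/\K$. In rank one we scale the metric of $\G/\K$ to have curvature at most $-1$.

Choose a maximal abelian subspace $\fa\subset\mathfrak p$, with centralizer $\fm$ in $\mathfrak k$, and a system of positive restricted roots. Let $\mathfrak n=\bigoplus_{\beta>0}\fg_\beta$, let $\sP$ be the minimal parabolic subgroup with Lie algebra $\fq=\fm\oplus\fa\oplus\mathfrak n$, and let $\sP^-=\sP^\tp$.

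Put $V=\bigwedge^{\dim\mathfrak n}\fg$, with the inner product induced by $B(\xi,\eta^\tp)$, and let $v$ be a unit vector spanning $\bigwedge^{\dim\mathfrak n}\mathfrak n$. For $x\in\G$ acting on $V$, we write $\|x\|=\sigma_1(x)\ge\sigma_2(x)\ge\cdots$ for the singular values and $\mu_1(x)\ge\mu_2(x)\ge\cdots$ for the moduli of the eigenvalues. For $Y\in\fa$,
\begin{equation}\label{eq:norm}
\log\|\exp Y\|=|Y|:=\sum_{\beta>0}\dim\fg_\beta\,|\beta(Y)|,\qquad
\log\frac{\sigma_1}{\sigma_2}(\exp Y)=\min_{\beta>0}|\beta(Y)|.
\end{equation}
The top eigenvalue of $\exp Y$ is attained at $wv$ for some $w$ in the normalizer $N_\K(\fa)$. The group $\exp\fm$ fixes all the vectors $wv$.

\subsection{The symplectic volume}
A representation $\pi_1(S)\to\G$ is \emph{good} if it is reductive and its centralizer is the center of $\G$. Good representations form an open set and have closed conjugation orbits. Their conjugacy classes form the manifold $\cX=\cX_\G(S)$, whose tangent spaces are the groups $H^1(S;\fg_\rho)$ \cite{G84,JM}. The form $\omega$ is the cup product defined by $B$. Zariski dense representations are good, and they form a Zariski open subset of $\Hom(\pi_1(S),\G)$ \cite[Proposition 8.2]{AB}. The volume of a quotient by a properly discontinuous action means the volume of a Borel set meeting each orbit once.

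Suppose that $S$ is triangulated as a $\Delta$-complex. A \emph{flat connection} assigns $h_e\in\G$ to each edge so that $h_{01}h_{12}=h_{02}$ on every triangle $[012]$. A gauge transformation is a $\G$-valued function $k$ on the vertices, and it replaces $h_{01}$ by $k_0^{-1}h_{01}k_1$. Gauge orbits correspond to conjugacy classes of representations. The simplicial formula for the cup product shows that $\omega$ pulls back to
\begin{equation}\label{eq:cup}
\frac12\sum_{[012]}\pm B\bigl(h_{01}^{-1}dh_{01}\wedge dh_{12}\,h_{12}^{-1}\bigr),
\end{equation}
with signs given by the orientations of the triangles.

\subsection{Anosov representations}\label{sec:anosov}
Let $|\gamma|$ be the word length and $|\gamma|_\infty=\lim|\gamma^n|/n$ the stable length. By \cite{KLP,BPS}, a representation $\rho$ is Anosov for $\sP$ if and only if
\begin{equation}\label{eq:anosov}
\frac{\sigma_2}{\sigma_1}(\rho(\gamma))\le be^{-a|\gamma|}\qquad(\gamma\in\pi_1(S))
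\end{equation}
for some $a,b>0$. These constants can be chosen locally uniformly in $\rho$. By Kassel and Potrie \cite[Proposition 1.2]{KP}, it is equivalent to ask that $(\mu_2/\mu_1)(\rho(\gamma))\le e^{-a|\gamma|_\infty}$ for some $a>0$ and all $\gamma$. In rank one, \eqref{eq:anosov} says that the orbit map is a quasi-isometric embedding.

\begin{lem}\label{lem:equi}
The maps $\rho\mapsto[\rho(\gamma)]\in\mathbb P(\End V)$, for $\gamma\in\pi_1(S)$, are equicontinuous at every Anosov representation.
\end{lem}
\begin{proof}
Work in a neighborhood where \eqref{eq:anosov} is uniform, and let $|\gamma|\ge k$. Up to an error exponentially small in $k$, the class $[\rho(\gamma)]$ is the rank one class determined by the top left and right singular directions of $\rho(\gamma)$. Multiplying a matrix on the right by a bounded element of $\G$ moves its top left singular direction by at most a constant times $\sigma_2/\sigma_1$ \cite[Appendix A]{BPS}, and the same holds with the sides exchanged. So, up to another such error, these directions are determined by the first and last $k$ letters of a geodesic word for $\gamma$. There are only finitely many words of length at most $k$.
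\end{proof}

\subsection{Fuchsian representations}
Both constructions of Section~\ref{sec:deform} start from the following embedding of $\SL_2(\bR)$. Let $a_1,b_1,\dots,a_g,b_g$ be standard generators of $\pi_1(S)$.

\begin{lem}\label{lem:tau}
There is a homomorphism $\tau:\SL_2(\bR)\to\G$ commuting with transposition for which the image $(E,H,F)$ of the standard $\mathfrak{sl}_2$-triple has these properties.
\begin{itemize}
\item[(i)] $H\in\fa$, and $\beta(H)=2$ for each simple root $\beta$.
\item[(ii)] $\langle\exp(F)v,wv\rangle\ne0$ for each $w\in N_\K(\fa)$.
\item[(iii)] If $j:\pi_1(S)\to\SL_2(\bR)$ is discrete and faithful, then $\tau\circ j$ is Anosov. It is a limit of representations whose restrictions to $\langle a_1,b_1\rangle$ are Zariski dense.
\end{itemize}
\end{lem}
\begin{proof}
Let $\mathfrak t\subset\fm$ be maximal abelian, so that $\mathfrak t\oplus\fa$ is a Cartan subalgebra. For each simple restricted root $\beta$, the complexification of $\fg_\beta$ is a sum of root lines of $\mathfrak t\oplus\fa$. Choose $E_\beta\in\fg_\beta$ with a non-zero component in each of them. The bracket $[E_\beta,E_\beta^\tp]$ is a positive multiple of the coroot of $\beta$, and the vector $H$ defined by (i) is a positive combination of the simple coroots. After rescaling the $E_\beta$, the elements $E=\sum E_\beta$, $H$ and $F=E^\tp$ therefore form an $\mathfrak{sl}_2$-triple. It integrates to $\tau$ because $\G$ is linear. The eigenvalues of $\operatorname{ad}H$ are even, so $\tau(-1)$ is central and acts trivially on $V$.

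For (ii), put $\sP'=w\sP^-w^{-1}$, with Lie algebra $\fq'$. Use the Bruhat decomposition to write $\exp F=p'w'p$ with $p'\in\sP'$, $w'\in N_\K(\fa)$ and $p\in\sP$. Since $2F=H-\Ad(\exp(-F))H$ and $H\in\fq\cap\fq'$, we have
\[
\Ad(p)F\in\fq+\Ad(w')^{-1}\fq'.
\]
The left side has a non-zero component in $\fg_{-\beta}$ for every simple $\beta$. Hence $w'^{-1}\sP'w'=\sP^-$, and so $\exp F\in w\sP^-\sP$. Since $\sP$ preserves the line $\bR v$, this gives (ii).

The representation $\tau\circ j$ is Anosov by (i) and \eqref{eq:norm}. Conjugate $j$ so that $j(a_1)$ is diagonal. Choose $z\in\exp(\mathfrak t\oplus\fa)$ near $1$ at which the roots of $\mathfrak t\oplus\fa$ take distinct values. As $z$ commutes with $\tau j(a_1)$, replacing $\tau j(b_1)$ by $\tau j(b_1)z$ gives a representation. Consider the Zariski closure of the image of $\langle a_1,b_1\rangle$. It contains $\tau j(a_1)$ and $\tau j(b_1a_1b_1^{-1})$, hence $\tau(\SL_2(\bR))$, and hence $z$. Its Lie algebra contains $E$ and $F$ and is $\Ad(z)$-invariant, so it contains $\fg_{\pm\beta}$ for all simple $\beta$. These spaces generate a non-zero ideal, which must be $\fg$.
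\end{proof}

\section{Energy sublevel sets}\label{sec:energy}

In this section the rank of $\G$ is arbitrary. We write $\cT$ for the Teichm\"uller space of $S$.

\subsection{Harmonic maps}\label{sec:harmonic}
Let $X\in\cT$. By Corlette's theorem \cite{Cor}, a representation $\rho$ is reductive if and only if it has an equivariant harmonic map $f:\widetilde X\to\G/\K$. Such a map minimizes the energy $\frac12\int_X|df|^2$, and we denote the minimum by $\cE(X,\rho)$. The map $f$ reduces the flat bundle to $\K$ and splits the connection as $A+\Psi$, where $A$ is a $\K$-connection, $\Psi$ is a $\mathfrak p$-valued $1$-form, and
\begin{equation}\label{eq:hitchin}
F_A+\tfrac12[\Psi\wedge\Psi]=0,\qquad d_A\Psi=0,\qquad d_A{*\Psi}=0.
\end{equation}
The second variation of the energy along a $\mathfrak p$-valued section $\xi$ is a positive multiple of $\int|d_A\xi|^2+|[\Psi,\xi]|^2$. If $\rho$ is good, this is positive definite. In that case $f$ is unique by convexity, and it depends smoothly on $(X,\rho)$ by the implicit function theorem.

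Thus $\cE$ is a smooth $\Mod(S)$-invariant function on $\cT\times\cX$. We use two standard properties of it; see \cite{Wen}.
\begin{itemize}
\item[(E1)] If the marked surfaces $X$ and $Y$ are $K$-quasiconformally equivalent, then $\cE(Y,\rho)\le K\cE(X,\rho)$.
\item[(E2)] The derivative $d_X\cE$ along a Beltrami differential is a fixed multiple of the real part of its pairing with the Hopf differential $B(\Psi^{1,0},\Psi^{1,0})$.
\end{itemize}

\subsection{An estimate on one Riemann surface}
Fix a hyperbolic surface of genus two with a geodesic triangulation. Let $X_g$ be a connected cover of degree $g-1$, marked by $S$ and given the lifted triangulation.

\begin{lem}\label{lem:one}
For every $L>0$ there is $C=C(\G,L)$ such that
\[
\vol\{[\rho]\in\cX:\cE(X_g,\rho)\le Lg\}\le C^g.
\]
\end{lem}
\begin{proof}
The entries of all the matrices $h_e$ and $h_e^{-1}$ embed the flat connections as a closed subset of $\bR^M$, with $M=O(g)$. For $x\in\bR^M$, let $|x|_e$ be the norm of the block of coordinates belonging to the edge $e$.

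\emph{Step 1: small representatives.} Suppose that $\cE(X_g,\rho)\le Lg$. The energy density $u$ of the harmonic map $f$ satisfies $\Delta u\ge-2u$ by the Bochner formula. So its value at a point of $\widetilde X_g$ is at most a constant times its integral over the unit ball about that point. If $r_e$ is the length of the image of an edge $e$, it follows that $\sum r_e^2\le Cg$, and hence that $\sum r_e\le Cg$. Lift the values of $f$ at the vertices equivariantly to elements $k_i\in\G$. Then $h_{01}=k_0^{-1}k_1$ defines a flat connection $x$ representing $\rho$, and $\sum_e\log(1+|x|_e)\le Cg$.

For $z\in(0,1)^M$ put
\[
\Theta_z(x)=\sum_{i=1}^M\log\bigl(1+(x_i-z_i)^2\bigr).
\]
This function is proper and the gauge orbit of $x$ is closed. So $\Theta_z$ attains a minimum on the orbit, and the minimum is at most $C_1g$ for some $C_1=C_1(\G,L)$.

\emph{Step 2: an algebraic gauge condition.} Let $Z$ be the semi-algebraic set of flat connections with discrete stabilizer. If the gauge group has dimension $k$, then $Z$ is a manifold of dimension $2N+k$. Let $\Sigma_z\subset Z$ be the set of points at which $\Theta_z$ is critical along the gauge orbit. For fixed $x$, the semi-algebraic map $z\mapsto d\Theta_z(x)$ has finite fibers, so $\{z:x\in\Sigma_z\}$ has dimension at most $M-k$. The set of pairs $(x,z)$ with $x\in\Sigma_z$ thus has dimension at most $2N+M$. We can therefore fix $z$ such that $\Sigma=\Sigma_z$ has dimension at most $2N$.

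The critical point equations at a vertex involve only the boundedly many adjacent edges. After clearing denominators, we see that $\Sigma$ is open in a real algebraic set defined by equations of degree at most $D=D(\G)$. Let $I$ be a set of $2N$ coordinates, with projection $p_I:\Sigma\to\bR^I$. Almost every fiber of $p_I$ is finite, and then consists of isolated points of an algebraic set defined in degree at most $D$. By Milnor's bound on the number of components \cite{Mil}, such a fiber has at most $D(2D-1)^{M-1}\le C^g$ points.

Put $\Sigma'=\Sigma\cap\{\Theta_z\le C_1g\}$. On $\Sigma'$ we have $\prod_i(1+x_i^2)\le C^g$. Integrating over the $2N$-dimensional strata, we obtain
\begin{equation}\label{eq:proj}
\int_{\Sigma'}|dx_I|\le C^g\int_{\bR^I}\prod_{i\in I}\frac{dx_i}{1+x_i^2}=C^g\pi^{2N}.
\end{equation}

\emph{Step 3: the size of the form.} Extend $B$ to a bilinear form on all matrices. Then \eqref{eq:cup} defines a polynomial form $\Omega=\sum_{i<j}\Omega_{ij}\,dx_i\wedge dx_j$ on $\bR^M$. Each row of $(\Omega_{ij})$ has boundedly many non-zero entries. If $i$ and $j$ belong to the edges $e$ and $e'$, then $|\Omega_{ij}|\le C(1+|x|_e)(1+|x|_{e'})$. Divide the rows and columns by these weights and apply Hadamard's inequality. This gives $|\Pf(\Omega_{ij})_{i,j\in I}|\le C^g$ on $\Sigma'$.

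By Step 1, the good points of $\Sigma'$ map onto a set containing our sublevel set. The volume of the latter is thus at most
\[
\int_{\Sigma'}\frac{|\Omega^N|}{N!}\le\sum_I\int_{\Sigma'}|\Pf(\Omega_{ij})_{i,j\in I}|\,|dx_I|.
\]
There are at most $2^M$ terms, so \eqref{eq:proj} finishes the proof.
\end{proof}

\subsection{Changing the Riemann surface}
We need only the quarter turn in Hitchin's circle action.

\begin{lem}\label{lem:turn}
For each $X\in\cT$ there is a symplectomorphism $\iota_X$ of $\cX$ such that
\[
\cE(X,\iota_X\rho)=\cE(X,\rho),\qquad (d_X\cE)(X,\iota_X\rho)=-(d_X\cE)(X,\rho).
\]
\end{lem}
\begin{proof}
The Hodge star rotates each cotangent plane, so $(A,*\Psi)$ solves \eqref{eq:hitchin} whenever $(A,\Psi)$ does. Let $\rho'$ be the holonomy of $A+*\Psi$. The same $\K$-reduction gives a harmonic map $f'$ for $\rho'$, so $\rho'$ is reductive. The second variation is unchanged, so $f'$ is unique. Consequently an element of the centralizer of $\rho'$ fixes $f'$, and it defines an automorphism of the $\K$-bundle preserving $A$ and $*\Psi$. This automorphism also preserves $A+\Psi$, so it is central. Hence $\rho'$ is good, and $\iota_X[\rho]=[\rho']$ defines a smooth map with $\iota_X^4=\mathrm{id}$.

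The energy is unchanged and the Hopf differential changes sign, which gives both identities by (E2). Finally, since $\mathfrak k\perp\mathfrak p$, the value of $\omega$ on two first order variations is
\[
\int_SB(\dot A_1\wedge\dot A_2)+\int_SB(\dot\Psi_1\wedge\dot\Psi_2).
\]
This does not change when both $\dot\Psi_i$ are replaced by $*\dot\Psi_i$.
\end{proof}

\begin{prop}\label{prop:sublevel}
For every $L>0$ there is $C=C(\G,L)$ such that, for all $g\ge2$ and all $X\in\cT$,
\[
\vol\{[\rho]\in\cX:\cE(X,\rho)\le Lg\}\le C^g.
\]
\end{prop}
\begin{proof}
Choose a smooth $\psi:\bR\to[0,1]$ that equals $1$ on $[0,Lg]$ and $0$ on $[2Lg,\infty)$, and put
\[
J(X)=\int_\cX\psi(\cE(X,\rho))\,d\vol(\rho).
\]
Let $X$ range over a compact set. By (E1), the integrand and its $X$-derivative are bounded and supported in one sublevel set of $\cE(X_g,\cdot)$. That set has finite volume by Lemma~\ref{lem:one}. We may therefore differentiate under the integral:
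\[
dJ(X)=\int_\cX\psi'(\cE(X,\rho))\,(d_X\cE)(X,\rho)\,d\vol(\rho).
\]
The substitution $\iota_X$ changes the sign of this integral, so it vanishes. Thus $J(X)=J(X_g)$, which is at most $C^g$ by Lemma~\ref{lem:one}.
\end{proof}

\subsection{The Bergman measure}
Let $(\theta_k)$ be an orthonormal basis of the square integrable holomorphic $(3g-3)$-forms on $\cT$. The \emph{Bergman measure} $\nu=\sum_k|\theta_k\wedge\overline{\theta_k}|$ is invariant under $\Mod(S)$. Part (i) below is an elementary estimate from the Bers embedding; for related bounds on this kernel see \cite{HM}.

\begin{lem}\label{lem:bergman}
\begin{itemize}
\item[(i)] For every $X\in\cT$, the set of points that are $3$-quasiconformally equivalent to $X$ has $\nu$-measure at least $6^{-(6g-6)}$.
\item[(ii)] If $\Gamma<\Mod(S)$ is torsion-free of finite index $n$, then $\nu(\cT/\Gamma)\le n\,(2g)!$.
\end{itemize}
\end{lem}
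\begin{proof}
(i) The Bers embedding centered at $X$ realizes $\cT$ as a domain in a normed space of complex dimension $3g-3$. Write $D_r$ for the ball of radius $r$. Nehari's inequality gives $\cT\subset D_{3/2}$. By the Ahlfors--Weill theorem, each $\varphi\in D_{1/2}$ lies in $\cT$ and is represented by a Beltrami differential of norm $2\|\varphi\|$ \cite{Gar}. So our set contains $D_{1/4}$. Taking a constant form as $\theta_1$ shows that $\nu\ge\mathrm{Leb}/\mathrm{Leb}(D_{3/2})$ on $\cT$, and (i) follows.

(ii) By McMullen \cite[Theorem 1.1]{McM}, $\cT$ has a complete invariant K\"ahler metric of bounded geometry and finite covolume whose K\"ahler form has a bounded primitive. By Gromov \cite{Gro}, its $L^2$ harmonic forms vanish outside degree $3g-3$. The $L^2$ index theorem of Cheeger and Gromov \cite{CG} then identifies the remaining $L^2$-Betti number with $|\chi(\cT/\Gamma)|$; see \cite[\S1]{McM}. This Betti number is the integral over $\cT/\Gamma$ of the sum of the squared pointwise norms of an orthonormal basis of harmonic $(3g-3)$-forms. Holomorphic top forms are harmonic, so $\nu(\cT/\Gamma)\le|\chi(\cT/\Gamma)|$. By Harer and Zagier \cite{HZ},
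\[
|\chi(\cT/\Gamma)|=n\,\frac{|\zeta(1-2g)|}{2g-2}=n\,\frac{\zeta(2g)\,(2g)!}{2g(g-1)(2\pi)^{2g}}\le n\,(2g)!.\qedhere
\]
\end{proof}

\section{Two families of Anosov representations}\label{sec:deform}

\subsection{Deformations of finite covers}\label{sec:covers}
In this subsection $\G$ has rank one. Let $\Lambda=\langle s_1,\dots,s_4\mid r\rangle$ be the standard presentation of the genus two surface group. By Lemma~\ref{lem:tau}(iii), we can fix a Zariski dense Anosov representation $\rho_0:\Lambda\to\G$.

Let $\Gamma<\Lambda$ have index $g-1$, and identify the corresponding cover with $S$. It has a cell structure with vertex set $I=\Gamma\backslash\Lambda$, an edge from $x$ to $xs_i$ for each $x\in I$ and each $i$, and an octagon for each $x\in I$. Put $C^0=C^2=\fg^I$ and $C^1=(\fg^I)^4$. Let $\Lambda$ act on $\fg^I$ by $(\gamma\xi)(x)=\Ad\rho_0(\gamma)\,\xi(x\gamma)$. The cochain complex computing $H^*(\Gamma;\fg_{\rho_0})$ is
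\[
C^0\xrightarrow{d_0}C^1\xrightarrow{d_1}C^2,\qquad
d_0\xi=(s_i\xi-\xi)_i,\qquad d_1u=\sum_i\frac{\partial r}{\partial s_i}u_i,
\]
where $\partial r/\partial s_i\in\bZ\Lambda$ are the Fox derivatives.

All constants below are independent of $\Gamma$. An operator is \emph{uniformly bounded} if both its $\ell^2$ and $\ell^\infty$ norms are bounded in this sense. Fixed elements of $\bZ\Lambda$ and of $\End\fg$ act by such operators.

\begin{lem}\label{lem:split}
There are uniformly bounded maps $J_0:C^1\to C^0$ and $J_1:C^2\to C^1$ with $J_0d_0=1$, $d_1J_1=1$ and $J_0J_1=0$.
\end{lem}
\begin{proof}
The vectors of $\fg$ with bounded $\Ad\rho_0(\Lambda)$-orbit form an invariant subspace. It is an ideal by Zariski density, and it is proper because $\rho_0$ is unbounded. So it is zero.

Consider the finite sums $\sum_\gamma Z_\gamma$ in $\End\fg$ with $\sum_\gamma\|Z_\gamma\Ad\rho_0(\gamma)\|\le\frac12$. They form a symmetric convex set. If this set were not all of $\End\fg$, a non-zero functional $\operatorname{tr}(\,\cdot\,W)$ would be bounded on it. Then $\Ad\rho_0(\gamma)^{-1}W$ would be bounded in $\gamma$, which is impossible. So we can choose such $Z_\gamma$ with $\sum Z_\gamma=1$. Taking adjoints for $B$, the same argument gives $Z'_\gamma$ with $\sum Z'_\gamma=1$ and $\sum\|\Ad\rho_0(\gamma)Z'_\gamma\|\le\frac12$.

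The operators $T=\sum Z_\gamma\gamma$ and $T'=\sum\gamma Z'_\gamma$ on $\fg^I$ have norm at most $\frac12$, and
\[
T-1=\sum Z_\gamma(\gamma-1),\qquad T'-1=\sum(\gamma-1)Z'_\gamma.
\]
The augmentation ideal of $\bZ\Lambda$ is generated as a left ideal by the $s_i-1$. It is generated as a right ideal by the $\partial r/\partial s_i$, because $H^2(\Lambda;\bZ\Lambda)=\bZ$. Therefore $T-1=Ld_0$ and $T'-1=d_1L'$ with $L$ and $L'$ uniformly bounded. Take $J_0=(T-1)^{-1}L$ and $J_1=(1-d_0J_0)L'(T'-1)^{-1}$.
\end{proof}

The space $\cH=\ker d_1\cap\ker J_0$ has dimension $2N$, and $p=1-d_0J_0-J_1d_1$ is a uniformly bounded projection onto it. We now carry out the usual Kuranishi construction with uniform constants.

For $u\in C^1$, assign $h_u(x,s_i)=\exp(u_i(x))\rho_0(s_i)$ to the edge from $x$ to $xs_i$. Let $R(u)\in C^2$ consist of the logarithms of the holonomies around the octagons. Each entry of $R(u)-d_1u$ is a fixed analytic function of eight entries of $u$, and it vanishes to second order at $0$. So on the ball $\|u\|_\infty\le2\epsilon$, the derivative of $R-d_1$ is $O(\epsilon)$ in both operator norms.

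Let $\epsilon>0$ be small, independently of $\Gamma$, and put $\cH_\epsilon=\{w\in\cH:\|w\|_\infty<\epsilon\}$. For $w\in\cH_\epsilon$, the contraction principle gives a unique $u=u(w)$ with $\|u\|_\infty\le2\epsilon$ and
\[
u=w-J_1(R(u)-d_1u).
\]
It is analytic in $w$, and its derivative is within $O(\epsilon)$ of the inclusion $\cH\to C^1$ in both norms. Applying $d_1$, $J_0$ and $p$ to the equation gives
\begin{equation}\label{eq:slice}
R(u)=0,\qquad J_0u=0,\qquad pu=w.
\end{equation}

Since $h_u$ is flat, there is a map $\phi_u:\Lambda\to\G$ with $\phi_u(1)=1$ and $\phi_u(\gamma s_i)=\phi_u(\gamma)h_u(\Gamma\gamma,s_i)$. It is equivariant for the representation $\rho_u=\phi_u|_\Gamma$. On a ball of any fixed radius in $\Lambda$, the map $\gamma\mapsto\phi_u(\gamma)o$ is within $O(\epsilon)$ of an isometric copy of the orbit map of $\rho_0$. By the local-to-global principle for quasi-geodesics in a hyperbolic space, for small $\epsilon$ it is a quasi-isometric embedding with uniform constants. Hence $\rho_u$ is Anosov.

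The representation $\rho_u$ is Zariski dense for $w=0$, and so for almost every $w$ by analyticity. We have thus defined a map
\[
f_\Gamma:\cH_\epsilon\to\cA_\G(S),\qquad w\mapsto[\rho_{u(w)}],
\]
outside a closed null set.

\begin{lem}\label{lem:box}
For small $\epsilon$ there is $c>0$ such that $\int_{\cH_\epsilon}|f_\Gamma^*\omega^N|/N!\ge c^g$ for all $\Gamma$.
\end{lem}
\begin{proof}
Let $\omega_0$ be the cup product on $\ker d_1$. The pairing $\sum_{x\in I}B$ identifies the dual of $C^*$ with the cellular chain complex with the same coefficients. Cap product with the fundamental class is a chain homotopy equivalence between the two complexes. A homotopy inverse is given by matrices over $\bZ\Lambda$ that do not depend on $\Gamma$, so it is uniformly bounded.

For $w\in\cH$, the functional $\langle p\,\cdot\,,w\rangle$ vanishes on $\operatorname{im}d_0$, so it is a cycle. The homotopy inverse turns it into a cocycle $w'$ with $\|w'\|_2\le C\|w\|_2$ and $|\omega_0(w,w')|=\|w\|_2^2$. We may replace $w'$ by the cohomologous cocycle $pw'\in\cH$. This shows that the singular values of $\omega_0|_\cH$ have a uniform positive lower bound.

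Triangulate each octagon in the same way and use \eqref{eq:cup}. This writes $\omega$ at $h_u$ as a sum, over the octagons, of one fixed smooth form in the adjacent entries of $u$. So $f_\Gamma^*\omega=\omega_0|_\cH+O(\epsilon)$ in the $\ell^2$ operator norm. For small $\epsilon$, its Pfaffian therefore has absolute value at least $c^g$.

Finally, $\cH_\epsilon$ contains a $2N$-dimensional central section of a cube of side $c\epsilon$. By Vaaler's theorem \cite{Vaa}, such a section has volume at least $(c\epsilon)^{2N}$.
\end{proof}

\begin{lem}\label{lem:mult}
For small $\epsilon$ there is $C$ such that each point of $\cM_\G(S)$ is represented by $f_\Gamma(w)$ for at most $C^g$ pairs $(\Gamma,w)$.
\end{lem}
\begin{proof}
Fix one pair $(\Gamma,w)$ and let $(\Gamma',w')$ give the same point. Write $u=u(w)$, $u'=u(w')$ and $I'=\Gamma'\backslash\Lambda$. There are an isomorphism $\theta:\Gamma'\to\Gamma$ and an element $b\in\G$ with $b\rho_{u'}b^{-1}=\rho_u\circ\theta$. The sets $\phi_u(\Lambda)o$ and $b\phi_{u'}(\Lambda)o$ have the same limit set. By the Morse lemma, each is at uniformly bounded Hausdorff distance from the union of the geodesics joining limit points. So there is a $\theta$-equivariant map $q:\Lambda\to\Lambda$ such that
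\[
k(\gamma)=\phi_u(q(\gamma))^{-1}\,b\,\phi_{u'}(\gamma)
\]
lies in a fixed compact set $\mathcal K\subset\G$. The functions $k(\gamma)$ and $m_i(\gamma)=q(\gamma)^{-1}q(\gamma s_i)$ descend to $I'$, and $q$ descends to $\bar q:I'\to I$. Since both embeddings are uniformly quasi-isometric, the $m_i$ have bounded word length, and the fibers of $q$ have at most $D=O(1)$ points. The fibers of $\bar q$ satisfy the same bound because $\theta$ is bijective. Moreover,
\begin{equation}\label{eq:record}
h_{u'}(x,s_i)=k(x)^{-1}\,g_i(x)\,k(xs_i),
\end{equation}
where $g_i(x)$ is the holonomy of $h_u$ along the word $m_i(x)$ starting at $\bar q(x)$.

Partition $\mathcal K$ into finitely many pieces, so that $k^{-1}k'=\exp\xi$ with $|\xi|\le\epsilon$ whenever $k$ and $k'$ lie in the same piece. Lift $\bar q$ to an injection $I'\to I\times\{1,\dots,D\}$. Record its image and the image of the base point. For each $x$ in the image, also record the elements $m_i(x)$, the second coordinates of the points $xs_i$, and the piece containing $k(x)$. There are at most $C^g$ possible records.

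The first coordinate of $xs_i$ is $\bar q(x)m_i(x)$. So a record determines the pointed $\Lambda$-set $I'$, hence $\Gamma'$, and it also determines the $g_i(x)$. If $(\Gamma',w'')$ has the same record, then \eqref{eq:record} shows that $h_{u''}$ is obtained from $h_{u'}$ by a gauge transformation $\exp\xi$ with $\|\xi\|_\infty\le\epsilon$. Therefore
\[
u''-u'=d_0\xi+O(\epsilon\|\xi\|_\infty)
\]
in $\ell^\infty$. Applying $J_0$ and using \eqref{eq:slice} gives $\|\xi\|_\infty=O(\epsilon\|\xi\|_\infty)$. For small $\epsilon$ this forces $\xi=0$, and so $w''=w'$.
\end{proof}

\subsection{Goldman flows in higher rank}\label{sec:flow}
In this subsection $\G$ has rank at least two and $S$ is fixed. The curve $\alpha=[a_1,b_1]$ splits $\pi_1(S)$ as $\Gamma_1*_{\langle\alpha\rangle}\Gamma_2$, where $\Gamma_1=\langle a_1,b_1\rangle$. Take $\tau$ from Lemma~\ref{lem:tau} and fix $Q\in\fa\setminus\bR H$.

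\subsubsection{Choosing an open set}
In $\SL_2(\bR)$ put
\[
\mathsf a_x=\begin{pmatrix}e^{x/2}&0\\0&e^{-x/2}\end{pmatrix},\quad
\mathsf n_d=\begin{pmatrix}\cosh\frac d2&\sinh\frac d2\\ \sinh\frac d2&\cosh\frac d2\end{pmatrix},\quad
\mathsf r=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
\]
Let $\eta_1$ be the unit vector along $\exp(F)v$, which spans the top eigenline of $E+F$ on $V$. Let $\eta_2=\tau(\mathsf r)\eta_1$. The element $\tau(\mathsf r)$ lies in $N_\K(\fa)$, since it sends the regular vector $H$ to $-H$. So Lemma~\ref{lem:tau}(ii) gives $\kappa\in(0,\frac12]$ with
\begin{equation}\label{eq:kappa}
\langle\eta_i,wv\rangle^2\ge2\kappa\qquad(i=1,2,\ w\in N_\K(\fa)).
\end{equation}
Put $\epsilon=\kappa^2/16$ and $R=\log(1/\kappa)$.

Take a discrete faithful $j:\pi_1(S)\to\SL_2(\bR)$ with $j(\alpha)=\pm\mathsf a_\ell$, where $\ell>0$ is small. The elements of $\Gamma_1\setminus\langle\alpha\rangle$ move the axis of $j(\alpha)$ to one side, and those of $\Gamma_2\setminus\langle\alpha\rangle$ move it to the other. Conjugating by $\operatorname{diag}(1,-1)$ if necessary, we assume that the first side is the one towards which $\mathsf n_d$ translates for $d>0$. The double cosets of $\langle\alpha\rangle$ in $\Gamma_i\setminus\langle\alpha\rangle$ then have a set $W_i$ of representatives with
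\[
j(\gamma)=\pm\mathsf a_x\mathsf n_d\mathsf r\mathsf a_y\quad(\gamma\in W_1),\qquad
j(\gamma)=\pm\mathsf a_x\mathsf r\mathsf n_d\mathsf a_y\quad(\gamma\in W_2).
\]
Here $|x|,|y|\le\ell$, and $d$ is the distance from the axis to its translate. By the collar lemma, $d\to\infty$ uniformly in $\gamma$ as $\ell\to0$. So $\tau j(\gamma)/\|\tau j(\gamma)\|$ tends to $\eta_i\eta_{3-i}^\tp$, uniformly over $\gamma\in W_i$. Fix $j$ for which the error is less than $\epsilon/2$.

Consider representations $\rho$ near $\tau\circ j$ that are normalized by
\[
\rho(\alpha)=\tau(\pm1)\exp(Z+\lambda),\qquad Z\in\fm\text{ near }0,\quad\lambda\in\fa\text{ near }\ell H/2.
\]
As $\lambda$ is regular, the map $(x,Z,\lambda)\mapsto x\exp(Z+\lambda)x^{-1}$ is a submersion to $\G$. Thus every representation near $\tau\circ j$ can be normalized by a small conjugation, and an open set of good normalized representations has open image in $\cX$. By Lemmas~\ref{lem:equi} and~\ref{lem:tau}(iii), there is a non-empty bounded open set $\cN$ of normalized representations such that the following hold for $\rho\in\cN$.
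\begin{itemize}
\item[(N1)] The restriction $\rho|_{\Gamma_1}$ is Zariski dense, and \eqref{eq:anosov} holds with uniform constants.
\item[(N2)] For $\gamma\in W_i$, the operator $\rho(\gamma)/\|\rho(\gamma)\|$ is within $\epsilon$ of $\pm\eta_i\eta_{3-i}^\tp$.
\item[(N3)] We have $\beta(\lambda)\ge\ell/2$ for every $\beta>0$, and $\delta(\lambda):=\min_{x\in\bR}|Q+x\lambda|$ is at least a constant $\delta_0>0$.
\item[(N4)] We have $\|\exp(xZ)-1\|\le\kappa/2$ on $V$ whenever $|x|\le2R/\ell$.
\end{itemize}

Let $\rho_t$ be equal to $\rho$ on $\Gamma_1$ and to $\exp(tQ)\rho\exp(-tQ)$ on $\Gamma_2$. By Goldman \cite{G86}, $\Phi_t[\rho]=[\rho_t]$ is the Hamiltonian flow of a multiple of $B(Q,\lambda)$, where $\lambda$ is the Jordan projection of $\rho(\alpha)$. It is complete on the open subset of $\cX$ where $\lambda$ is regular and $\rho|_{\Gamma_1}$ is Zariski dense. In particular it preserves $\vol$.

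\subsubsection{Returning to the Anosov locus}
Call a positive integer $t$ a \emph{return time} for $\rho\in\cN$ if
\[
\Bigl\|\exp\Bigl(t\,\frac{\beta(Q)}{\beta(\lambda)}Z\Bigr)-1\Bigr\|<\frac\kappa2\qquad\text{for every }\beta>0.
\]
The powers of an element of a compact group accumulate at the identity. Applying this in a product of copies of $\exp\fm$, we see that every $\rho\in\cN$ has infinitely many return times.

An element of $\pi_1(S)$ that is not conjugate into $\Gamma_1$ or $\Gamma_2$ is conjugate to a word
\begin{equation}\label{eq:word}
\gamma=\gamma_1\alpha^{k_1}\gamma_2\alpha^{k_2}\cdots\gamma_{2n}\alpha^{k_{2n}},
\end{equation}
with $n\ge1$, $\gamma_i\in W_1$ for odd $i$ and $\gamma_i\in W_2$ for even $i$. On $V$ we have $\rho_t(\gamma)=\prod_i\rho(\gamma_i)c_i$, where
\[
c_i=\exp(k_iZ+Y_i),\qquad Y_i=k_i\lambda+(-1)^{i+1}tQ.
\]

\begin{prop}\label{prop:return}
If $t$ is a return time for $\rho\in\cN$, then $\rho_t$ is Anosov. Moreover, for $\gamma$ as in \eqref{eq:word},
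\begin{equation}\label{eq:length}
(\kappa/2)^{2n}\le\frac{\mu_1(\rho_t(\gamma))}{\prod_i\|\rho(\gamma_i)\|\,e^{|Y_i|}}\le1.
\end{equation}
\end{prop}
\begin{proof}
Let $k\in\bZ$, $Y=k\lambda\pm tQ$ and $c=\exp(kZ+Y)$, so that $\|c\|=e^{|Y|}$. We first show that
\begin{equation}\label{eq:nocancel}
|\langle\eta_i,c\eta_i\rangle|\ge\kappa\|c\|\qquad(i=1,2).
\end{equation}
Choose $w$ with $\exp(Y)wv=\|c\|wv$. Suppose that $|\beta(Y)|\ge R$ for all $\beta$. Then $c$ multiplies $wv$ by $\|c\|$, and it preserves the orthogonal complement, where its norm is at most $\kappa\|c\|$. So \eqref{eq:kappa} gives \eqref{eq:nocancel}.

Otherwise $|k\pm t\beta(Q)/\beta(\lambda)|\le2R/\ell$ for some $\beta>0$. By (N4) and the definition of a return time, $\|\exp(kZ)-1\|\le\kappa$. The operator $\exp Y$ is symmetric and positive, so $\langle\eta_i,\exp(Y)\eta_i\rangle\ge2\kappa\|c\|$ by \eqref{eq:kappa}. Again \eqref{eq:nocancel} follows.

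Now let $\gamma'\in W_i$ and let $z\in V$ satisfy $\|z\|\le\kappa/4$. By (N2) and \eqref{eq:nocancel},
\[
\frac{\rho(\gamma')\,c\,(\eta_{3-i}+z)}{\|\rho(\gamma')\|\,\|c\|}=s\eta_i+z',\qquad|s|\ge\frac{3\kappa}4,\quad\|z'\|\le2\epsilon.
\]
Since $\|z'/s\|\le\kappa/4$, this can be iterated along any power of the word \eqref{eq:word}. That proves the lower bound in \eqref{eq:length}. The upper bound holds because norms are submultiplicative.

The same submultiplicativity on $\bigwedge^2V$ bounds $\mu_1\mu_2$. Dividing by $\mu_1^2$ gives
\[
\frac{\mu_2}{\mu_1}(\rho_t(\gamma))\le\prod_i\frac4{\kappa^2}\cdot\frac{\sigma_2}{\sigma_1}(\rho(\gamma_i))\cdot\frac{\sigma_2}{\sigma_1}(c_i).
\]
By (N2), the $i$th factor is at most $4\epsilon/\kappa^2=1/4$. By (N1), (N3) and \eqref{eq:norm}, it is also at most $be^{-a(|\gamma_i|+|k_i|)}$, where $a,b>0$ may depend on $t$. Hence it is at most $e^{-a'(|\gamma_i|+|k_i|)}$ for some $a'>0$. So the eigenvalue gap of $\rho_t(\gamma)$ is exponential in $|\gamma|_\infty$. For elements conjugate into $\Gamma_1$ or $\Gamma_2$ the same holds by (N1). The criterion of Kassel and Potrie now shows that $\rho_t$ is Anosov.
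\end{proof}

Let $\cU\subset\cX$ be the image of $\cN$. Let $\cU_t\subset\cU$ be the image of the set of $\rho\in\cN$ for which $t$ is a return time. These sets are open, and $\cY_t=\Phi_t(\cU_t)$ lies in $\cA_\G(S)$. We bound the overlaps of the $\cY_t$ in the moduli space by reducing to Dehn twists, as in \cite{CJ}.

\begin{lem}\label{lem:overlap}
There are $t_0$ and $D$ such that, for every $x\in\cX$, at most $D$ pairs $(\varphi,t)\in\Mod(S)\times\bZ$ satisfy $t\ge t_0$ and $\varphi x\in\cY_t$.
\end{lem}
\begin{proof}
Write $L_x(\gamma)=\log\mu_1(x(\gamma))$, and let $T$ be a Dehn twist along $\alpha$. Choose a finite set $\mathcal C$ of oriented simple closed curves, consisting of $\alpha$ and of curves that lie in and fill its two sides. The group of mapping classes fixing each member of $\mathcal C$ contains $\langle T\rangle$ with finite index. The lengths of these curves do not change along the flow, so they are bounded by one constant $L_0$ on all the $\cY_t$.

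By \eqref{eq:length} and (N3), an element of the form \eqref{eq:word} has length at least $2n(\delta_0t+\log(\kappa/2))$ on $\cY_t$. Choose $t_0$ so that this exceeds $L_0$ for $t\ge t_0$.

We may assume that $x$ itself lies in $\bigcup_{t\ge t_0}\cY_t$. If $\varphi x$ does too, then $L_x(\varphi^{-1}\gamma)\le L_0$ for $\gamma\in\mathcal C$. So $\varphi^{-1}\gamma$ is conjugate into $\Gamma_1$ or $\Gamma_2$, and (N1) then bounds its stable length. This confines $\varphi$ to a fixed finite union of cosets $\langle T\rangle\psi$.

It remains to bound $|k|$ and $|s-t|$ when $y\in\cY_t$ and $T^ky\in\cY_s$. These two points have the same $\lambda$. Fix $\gamma_1\in W_1$ and $\gamma_2\in W_2$, and put $\zeta_i=\gamma_1\alpha^i\gamma_2\alpha^{-i}$. By \eqref{eq:length}, $L_y(\zeta_i)=2|i\lambda+tQ|+O(1)$. For the appropriate direction of $T$, we have $L_{T^ky}(\zeta_i)=L_y(\zeta_{i+k})$. Therefore
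\[
|i\lambda+sQ|=|(i+k)\lambda+tQ|+O(1)\qquad(i\in\bZ),
\]
with an error independent of $y$, $i$, $k$, $s$ and $t$. Minimizing over $i$ gives $s\delta(\lambda)=t\delta(\lambda)+O(1)$, so $|s-t|=O(1)$. We may thus replace $s$ by $t$ in the displayed formula. Sum it over $i=0,k,\dots,(n-1)k$, divide by $n$, and let $n\to\infty$. The result is $|k|\,|\lambda|=O(1)$.
\end{proof}

\section{The proofs of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:domain}]
Consider the $\Mod(S)$-invariant set
\[
\mathcal D=\{(X,[\rho])\in\cT\times\cX:\cE(X,\rho)\le12\pi(g-1)\},
\]
and let $\mathbf m$ be the restriction of $\nu\times\vol$ to $\mathcal D$.

The curvature of $\G/\K$ is at most $-1$. So the theorem of Deroin and Tholozan \cite{DT} gives, for every $\rho$, a hyperbolic surface $X\in\cT$ and a $\rho$-equivariant $1$-Lipschitz map $\widetilde X\to\G/\K$. Hence $\cE(X,\rho)\le\operatorname{area}(X)=4\pi(g-1)$. By (E1) and Lemma~\ref{lem:bergman}(i), every Borel set $W\subset\cX$ satisfies
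\begin{equation}\label{eq:fiber}
\mathbf m(\cT\times W)\ge6^{-(6g-6)}\vol(W).
\end{equation}

Let $W\subset U$ be a Borel set meeting each orbit in $U$ once. Point stabilizers in $U$ are finite, so they have order at most $84(g-1)$ by Kerckhoff's realization theorem \cite{Ker} and the Hurwitz bound. Thus each point of $\cX$ lies in $\varphi W$ for at most $84(g-1)$ elements $\varphi$.

Choose a torsion-free subgroup of $\Mod(S)$ of finite index $n$, with a Borel fundamental domain $\mathcal F\subset\cT$. Each point of $\cT$ lies in $\varphi^{-1}\mathcal F$ for exactly $n$ elements $\varphi\in\Mod(S)$. By the invariance of $\mathbf m$,
\begin{align*}
n\,\mathbf m(\cT\times W)&=\sum_\varphi\mathbf m(\varphi^{-1}\mathcal F\times W)=\sum_\varphi\mathbf m(\mathcal F\times\varphi W)\\
&\le84(g-1)\,\mathbf m(\mathcal F\times\cX).
\end{align*}
Proposition~\ref{prop:sublevel} and Lemma~\ref{lem:bergman}(ii) give $\mathbf m(\mathcal F\times\cX)\le C^g\,n\,(2g)!$. Together with \eqref{eq:fiber}, this proves the theorem.
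\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
The upper bound is Theorem~\ref{thm:domain} with $U=\cA_\G(S)$. For the lower bound, let $s(n)$ be the number of subgroups of index $n$ in $\Lambda$. M\"uller and Puchta \cite{MP} proved that $s(n)\sim2n\,(n!)^2$. Since $s(n)\ge1$ and $(n!)^2\ge4^{-n}(2n)!$, we have $s(g-1)\ge c^g(2g)!$ for all $g\ge2$. By Lemma~\ref{lem:mult}, the area formula and Lemma~\ref{lem:box},
\[
C^g\vol\cM_\G(S)\ge\sum_{[\Lambda:\Gamma]=g-1}\int_{\cH_\epsilon}\frac{|f_\Gamma^*\omega^N|}{N!}\ge c^g\,s(g-1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In rank one the volume is finite by Theorem~\ref{thm:growth}. Suppose that the rank is at least two, and use the notation of Section~\ref{sec:flow}. Since $\Phi_t$ preserves volume, Lemma~\ref{lem:overlap} gives
\[
D\vol\cM_\G(S)\ge\sum_{t\ge t_0}\vol(\cY_t)=\sum_{t\ge t_0}\vol(\cU_t).
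\]
Every point of the non-empty open set $\cU$ lies in infinitely many $\cU_t$, so the last sum diverges.
\end{proof}

\section{Questions}\label{sec:questions}

\subsection{The exponential factor}
The constants in our upper and lower bounds come from unrelated arguments, and we do not compute the volume in any new case.

\begin{question}
For $\G$ of rank one, does $\bigl(\vol\cM_\G(S)/(2g)!\bigr)^{1/g}$ converge as $g\to\infty$? If so, what is the limit for quasi-Fuchsian space?
\end{question}

\subsection{Individual components}
In higher rank, Theorem~\ref{thm:main} concerns the total volume. It does not describe how this volume is distributed among the components.

\begin{question}
If $\G$ has rank at least two, can a connected component of $\cM_\G(S)$ have finite volume?
\end{question}

\begin{thebibliography}{99}
\bibitem{AB} N. A'Campo and M. Burger, \emph{R\'eseaux arithm\'etiques et commensurateur d'apr\`es G. A. Margulis}, Invent. Math. 116 (1994).
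\bibitem{AKKLJ} H. An, H. Kim, M. Kim, S. Lee and H. Jung, \emph{The thick part of the $\mathrm{PSL}_n(\bR)$-Hitchin-Riemann moduli space has infinite volume}, arXiv:2607.06554.
\bibitem{BPS} J. Bochi, R. Potrie and A. Sambarino, \emph{Anosov representations and dominated splittings}, J. Eur. Math. Soc. 21 (2019).
\bibitem{Cao1} S. Cao, \emph{On the asymptotics of the volume of Hitchin moduli spaces}, arXiv:2609.09795.
\bibitem{Cao2} S. Cao, \emph{Localization and recursion of weighted Goldman volume on $\mathrm{SL}(3,\bR)$-Hitchin component}, arXiv:2610.37317.
\bibitem{CG} J. Cheeger and M. Gromov, \emph{Bounds on the von Neumann dimension of $L^2$-cohomology and the Gauss--Bonnet theorem for open manifolds}, J. Differential Geom. 21 (1985).
\bibitem{CJ} S. Choi and H. Jung, \emph{The volumes of the Hitchin-Riemann moduli spaces are infinite}, arXiv:2305.10093.
\bibitem{Cor} K. Corlette, \emph{Flat $G$-bundles with canonical metrics}, J. Differential Geom. 28 (1988).
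\bibitem{DT} B. Deroin and N. Tholozan, \emph{Dominating surface group representations by Fuchsian ones}, Int. Math. Res. Not. (2016).
\bibitem{DH} J. Duistermaat and G. Heckman, \emph{On the variation in the cohomology of the symplectic form of the reduced phase space}, Invent. Math. 69 (1982).
\bibitem{Gar} F. Gardiner, \emph{Teichm\"uller theory and quadratic differentials}, Wiley, 1987.
\bibitem{G84} W. Goldman, \emph{The symplectic nature of fundamental groups of surfaces}, Adv. Math. 54 (1984).
\bibitem{G86} W. Goldman, \emph{Invariant functions on Lie groups and Hamiltonian flows of surface group representations}, Invent. Math. 85 (1986).
\bibitem{Gro} M. Gromov, \emph{K\"ahler hyperbolicity and $L_2$-Hodge theory}, J. Differential Geom. 33 (1991).
\bibitem{GW} O. Guichard and A. Wienhard, \emph{Anosov representations: domains of discontinuity and applications}, Invent. Math. 190 (2012).
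\bibitem{HZ} J. Harer and D. Zagier, \emph{The Euler characteristic of the moduli space of curves}, Invent. Math. 85 (1986).
\bibitem{Hit} N. Hitchin, \emph{The self-duality equations on a Riemann surface}, Proc. London Math. Soc. 55 (1987).
\bibitem{HM} G. Hu and H. Miyachi, \emph{Estimates of the Bergman kernel on Teichm\"uller space}, arXiv:2008.06818.
\bibitem{JM} D. Johnson and J. Millson, \emph{Deformation spaces associated to compact hyperbolic manifolds}, in Discrete groups in geometry and analysis, Birkh\"auser, 1987.
\bibitem{KM} J. Kahn and V. Markovi\'c, \emph{Counting essential surfaces in a closed hyperbolic three-manifold}, Geom. Topol. 16 (2012).
\bibitem{KLP} M. Kapovich, B. Leeb and J. Porti, \emph{A Morse lemma for quasigeodesics in symmetric spaces and Euclidean buildings}, Geom. Topol. 22 (2018).
\bibitem{KP} F. Kassel and R. Potrie, \emph{Eigenvalue gaps for hyperbolic groups and semigroups}, J. Mod. Dyn. 18 (2022).
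\bibitem{Kaw} S. Kawai, \emph{The symplectic nature of the space of projective connections on Riemann surfaces}, Math. Ann. 305 (1996).
\bibitem{Ker} S. Kerckhoff, \emph{The Nielsen realization problem}, Ann. of Math. 117 (1983).
\bibitem{Lab} F. Labourie, \emph{Cross ratios, Anosov representations and the energy functional on Teichm\"uller space}, Ann. Sci. \'Ec. Norm. Sup\'er. 41 (2008).
\bibitem{LM} F. Labourie and G. McShane, \emph{Cross ratios and identities for higher Teichm\"uller--Thurston theory}, Duke Math. J. 149 (2009).
\bibitem{McM} C. McMullen, \emph{The moduli space of Riemann surfaces is K\"ahler hyperbolic}, Ann. of Math. 151 (2000).
\bibitem{Mil} J. Milnor, \emph{On the Betti numbers of real varieties}, Proc. Amer. Math. Soc. 15 (1964).
\bibitem{MZ} M. Mirzakhani and P. Zograf, \emph{Towards large genus asymptotics of intersection numbers on moduli spaces of curves}, Geom. Funct. Anal. 25 (2015).
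\bibitem{MNS} G. Moore, N. Nekrasov and S. Shatashvili, \emph{Integrating over Higgs branches}, Comm. Math. Phys. 209 (2000).
\bibitem{MP} T. M\"uller and J.-C. Puchta, \emph{Character theory of symmetric groups and subgroup growth of surface groups}, J. London Math. Soc. 66 (2002).
\bibitem{RA} U. Remfort-Aurat, \emph{Simple-stable representations of surface groups in $\mathrm{PU}(2,1)$}, arXiv:2605.28891.
\bibitem{ST} G. Schumacher and S. Trapani, \emph{Estimates of Weil--Petersson volumes via effective divisors}, Comm. Math. Phys. 222 (2001).
\bibitem{Sun} Z. Sun, \emph{Volume of the moduli space of unmarked bounded positive convex $\mathbb{RP}^2$ structures}, arXiv:2001.01295.
\bibitem{Vaa} J. Vaaler, \emph{A geometric inequality with applications to linear forms}, Pacific J. Math. 83 (1979).
\bibitem{Wen} R. Wentworth, \emph{Energy of harmonic maps and Gardiner's formula}, Contemp. Math. 432 (2007).
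\end{thebibliography}

\end{document}
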